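# A Distributed APSP Algorithm with Near-Optimal Time and Near-Optimal Messages

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a randomized CONGEST algorithm for exact All-Pairs Shortest Paths (APSP) that takes $\tilde O(n)$ rounds and sends $\tilde O(n^2)$ messages in total. Both bounds are optimal up to polylogarithmic factors. To our knowledge, reaching either bound previously cost a factor of $n$ in the other, even in unweighted graphs. In particular, the trade-off of Dufoulon, Pai, Pandurangan, Pemmaraju, and Robinson [PODC 2025], with $\tilde O(n^{2-\varepsilon})$ rounds and $\tilde O(n^{2+\varepsilon})$ messages, is not inherent.

The result covers directed graphs with polynomially bounded integer weights, which may be negative, and it extends to asynchronous networks. With nonnegative weights and $k$ sources, $\tilde O(m+nk)$ messages suffice.

We build on the approximate-cutter recursion of Ghaffari and Trygub [PODC 2024]. We run it between the vertices and a few servers that hold copies of dense parts of the network. The cutter is allowed an additive error, and we spend that error on the queues in front of the servers.

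## 1 Introduction and related work

This paper asks whether a network can compute all of its pairwise distances both quickly and with little communication. Algorithms that are near-optimal in time and messages at once are called *singularly optimal*. They are known for leader election [KPP+15] and minimum spanning tree [PRS17]. For APSP, each measure is understood on its own, but the known algorithms for the two are far apart. We show that one algorithm achieves both bounds.

The algorithm has two ingredients:

- **(I)** a single-source algorithm that, given suitable servers, sends only $\tilde O(n)$ messages however dense the graph is, and
- **(II)** a placement of servers that is cheap to set up and has enough bandwidth for all $n$ sources together.

Section 1.1 reviews the model and the earlier results. Section 1.2 states our results and outlines the method.

### 1.1 Time and Messages, Separately

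**The model.** The network is a connected undirected graph $G=(V,E)$ with $n\ge2$ vertices and $m$ edges. Each edge $\{u,v\}$ may carry an arc $(u,v)$, an arc $(v,u)$, or both. Arc weights are integers of absolute value $\mathrm{poly}(n)$, known to both endpoints. Distances follow arcs, while communication is possible in both directions of every edge.

Each vertex initially knows $n$ and its own $O(\log n)$-bit identifier. In every synchronous round it may send one $O(\log n)$-bit message to each neighbor. Local computation is free. We count rounds (*time*) and the total number of *messages*. In APSP, every vertex $v$ must learn $\mathrm{dist}(u,v)$ for all $u$. The notation $\tilde O$ hides $\mathrm{poly}(\log n)$ factors, and "w.h.p." means with probability $1-n^{-c}$ for any desired constant $c$.

APSP requires $\Omega(n)$ rounds in the worst case, and $\Omega(n^2)$ messages if the time is polynomial. Observation 3.10 recalls why.

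**APSP with optimal time.** Unweighted APSP takes $O(n)$ rounds [HW12, LP13]. For weighted graphs, following [Elk17, HNS17], Bernstein and Nanongkai [BN19] reached $\tilde O(n)$ rounds. Ghaffari and Trygub [GT24] matched this by scheduling $n$ copies of a single-source algorithm with polylogarithmic congestion. These near-linear-time algorithms send up to $\tilde\Theta(mn)$ messages, which is cubic in dense graphs.

**APSP with optimal messages.** Afek and Ricklin [AR93] reduced the message count of the standard APSP algorithm to $O(n^2\log n)$ by letting a center simulate each cluster of the network. Dufoulon et al. [DPP+25] solve weighted APSP with $\tilde O(n^2)$ messages in $\tilde O(n^2)$ rounds, also by simulation at cluster centers. Such a center can be a bottleneck, since it may have to receive $n^2$ messages over a few edges.

For unweighted graphs, [DPP+25] also obtain $\tilde O(n^{2-\varepsilon})$ rounds and $\tilde O(n^{2+\varepsilon})$ messages for every $\varepsilon\in[0,1]$. These are the best combined bounds that we know of. They leave open whether any trade-off is necessary, and whether one is attainable in weighted graphs.

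### 1.2 Time and Messages, Together

**Our results.** No trade-off is necessary, with or without weights.

**Theorem 1.1.** *There is a randomized distributed algorithm that, in any network without negative cycles, w.h.p. computes exact APSP in $\tilde O(n)$ rounds with $\tilde O(n^2)$ messages.*

The core of the proof is the following statement.

**Theorem 1.2.** *Suppose that the weights are nonnegative, and let $S$ be a set of $k\ge1$ sources. There is a randomized distributed algorithm after which, w.h.p., every vertex $v$ knows $\mathrm{dist}(\sigma,v)$ for all $\sigma\in S$. It uses $\tilde O(n)$ rounds and $\tilde O(m+nk)$ messages.*

We do not optimize the logarithmic factors, and we make no claim that the time is optimal for small $k$.

**Implications.** The algorithm also finds each vertex's predecessor on a shortest path, so running it on the reversed arcs yields exact routing tables. Aggregating the output over a spanning tree gives the diameter and the radius within the bounds of Theorem 1.1. The same bounds hold in asynchronous networks (Corollary 3.9).

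**Our approach to distributed APSP.** The key idea of [GT24] is to halve the range of distances recursively. An *approximate cutter* selects a slightly too large set of vertices for each range. Every vertex then joins only $O(\log n)$ subproblems, and so it speaks only polylogarithmically often. However, it speaks to all of its neighbors, which costs $\tilde\Theta(m)$ messages per source.

We partition the edges into expanders, called clusters, with each vertex in $O(\log n)$ of them. For each source, one *server* in each cluster knows the whole cluster. A vertex now speaks only to its servers, and they work out the effect on its neighbors. This costs $\tilde O(n)$ messages per source. Two difficulties remain.

The first is total bandwidth. A cluster with $s$ vertices and average degree $\delta$ generates about $sn$ messages over all sources. To receive them in $\tilde O(n)$ rounds, it needs about $s/\delta$ servers. Each server needs its own copy of the cluster's roughly $s\delta$ edges. The degree cancels, and copying costs about $s^2$ messages, which we can afford.

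The second is bursts. All $s$ vertices may address the same server in the same round on behalf of a single source. The cutter represents length by elapsed time, so the resulting queues distort its measurements. We show that the total waiting time along any path is nearly linear in the size of the subproblem. It therefore fits within the error that the cutter is already allowed.

**A few words about credit.** The recursion of Section 2 and its counting argument are adapted from [GT24], whose cutter uses the rounding of Nanongkai [Nan14]. Simulation at cluster centers is from [AR93, DPP+25]. Random-walk routing in distributed expanders appears in [GKS17], and gathering an expander at a high-degree vertex appears in [CSu22]. Random delays are from [LMR94, Gha15]. Section 3.5 implements the algorithm of Fischer et al. [FHL+25]. Our contributions are the replicated servers, the cutter that tolerates their queues, and the resulting bounds.

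## 2 Single-Source Shortest Paths in $\tilde O(n)$ Time and $\tilde O(n)$ Messages, given Servers

This section treats one source $\sigma\in S$ running alone, with nonnegative weights. We replace each weight $w$ by $nw+1$, so that all weights are positive. A simple path has fewer than $n$ arcs, so an original distance is recovered by dividing by $n$ and rounding down.

Write $d(v)=\mathrm{dist}(\sigma,v)$. For the analysis, fix a shortest-path tree, and let $p(v)$ be the parent of a reachable vertex $v\ne\sigma$.

### 2.1 Preliminaries

#### 2.1.1 Server Systems

**Definition 2.1.** A *server system* for $S$ consists of:

- a partition of $E$ into connected subgraphs, called *clusters*, with every vertex in at most $L=O(\log n)$ clusters;
- for every source and cluster $C$, a vertex of $C$, called the *server*, that knows all edges, arcs, and weights of $C$;
- for every source, cluster $C$, and vertex $v$ of $C$, a path in $C$ between $v$ and the corresponding server, called a *route*. It has at most $\rho=\tilde O(1)$ edges and is known to both of its ends.

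In addition, every edge must lie on $\tilde O(n)$ routes, counted over all sources. The bound $\rho\ge1$ is known to all vertices.

We construct a server system in Section 3.

All communication in this section is by *packets* of $\tilde O(1)$ bits, each of which travels along one route and carries that route in its header. We let an edge forward one packet per direction per round. This changes time and messages by polylogarithmic factors only. Waiting packets are queued under any fixed rule that never leaves an edge idle while a packet waits for it. A packet on a route of length zero arrives at once.

#### 2.1.2 Links and Tours

Let $H$ be the bipartite graph with a *link* between each vertex and each cluster containing it. A cluster is played by its server for $\sigma$, and a link is implemented by the corresponding route. The graph $H$ is connected, and the two ends of any arc share a cluster.

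For $K\subseteq V$, let $H[K]$ consist of $K$, the clusters meeting $K$, and the links between them. Its number of links $q(K)$ satisfies
$$|K|\le q(K)\le L|K|.$$

Suppose that $H[K]$ is connected and each server knows which of its vertices are in $K$. In a *tour*, one token explores $H[K]$ depth-first from a root vertex, turning back whenever it meets a node it has already visited. It crosses every link once in each direction and returns to the root within $2q(K)\rho$ rounds. A tour can count the links, spread a value from the root, or exchange a value across every link.

#### 2.1.3 Labels

A vertex becomes *settled* when it learns its distance, and it then reports that distance to its servers. Define the *labels*
$$\ell(\sigma)=0,\qquad \ell(v)=\min\{d(u)+w(u,v): (u,v)\text{ is an arc and }u\text{ is settled}\}\quad(v\neq\sigma).$$
The minimum of the empty set is $\infty$. We always have $\ell(v)\ge d(v)$, with equality if $v=\sigma$ or $p(v)$ is settled.

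Labels are not kept up to date at the vertices. Each server can evaluate the minimum over its own arcs, so one tour tells every $v\in K$ its current label and an arc attaining it.

### 2.2 An Algorithm Idea, Assuming *No Queues*

Suppose that a server could exchange packets with all its vertices in one step. We could then simulate [GT24] directly. Its cutter is a flood in which crossing an arc takes time proportional to the rounded weight. A vertex would report to its servers when it is reached, and a server would forward only the first arrival to each vertex. Each link would carry two packets per flood.

In reality, a server of degree $\delta$ may need $s/\delta$ rounds to receive one step's packets. Stretching every step by that amount would lose a polynomial factor in time. Instead, we let the flood run on the real clock, and we let it treat time spent in queues as extra length.

### 2.3 The Algorithm, using a Delay-Tolerant Cutter

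A *window* is an interval $I=[a,a+\Delta)$, where $\Delta$ is a power of two and $a$ is a multiple of $\Delta$. For $K\subseteq V$, put $K_I=\{v\in K:d(v)\in I\}$. The purpose of the procedure $\mathrm{Solve}(K,I)$ is to settle $K_I$.

**Definition 2.2.** A call $\mathrm{Solve}(K,I)$ is *valid* if $H[K]$ is connected and, when the call starts:

- **(P1)** every $v\in K$ is unsettled and has $d(v)\ge a$;
- **(P2)** for every $v\in K_I\setminus\{\sigma\}$, the parent $p(v)$ is settled or belongs to $K$.

The source starts the call $\mathrm{Solve}(V,[0,2^h))$, where $h=O(\log n)$ and $2^h$ exceeds all finite distances. This call is valid. Vertices that are unsettled at its end output $\infty$.

**The procedure $\mathrm{Solve}(K,I)$.**

1. By a tour, compute $q=q(K)$ and the labels of all vertices of $K$.
2. If $\Delta=1$, every $v\in K$ with $\ell(v)=a$ settles at distance $a$. A tour reports this to the servers, and the call returns.
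3. Otherwise, run the cutter below. It selects a set $U\subseteq K$.
4. For each connected component $H[K']$ of $H[U]$ in turn, call $\mathrm{Solve}(K',[a,a+\Delta/2))$.
5. Let $U'$ consist of the vertices of $U$ that are still unsettled. For each connected component $H[K']$ of $H[U']$ in turn, call $\mathrm{Solve}(K',[a+\Delta/2,a+\Delta))$.

Step 4 uses two tours of $H[K]$. The first tells the servers which vertices are in $U$. The second pauses whenever it reaches a vertex of $U$ that has not yet joined a child call. That vertex becomes the root of a child call, whose first tour discovers and marks its component. The paused tour resumes when the child returns. Step 5 is implemented in the same way. Thus only one call is active at any time.

**The cutter.** Put $T=3q\rho$. The root chooses a start time $2q\rho$ rounds ahead and announces it by a tour, together with $T$ and $I$. Time is measured from this start, and $T$ rounds represent a length of $\Delta$.

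- A vertex $v\in K$ *fires* once, either at time $\lceil(\ell(v)-a)T/\Delta\rceil$ or on receiving a wake-up, whichever comes first. It then sends a *notice* over each of its links.
- When a server receives the notice of $u$ at time $t$, each arc $(u,v)$ of its cluster with $v\in K$ is scheduled for time $t+\lceil w(u,v)T/\Delta\rceil$. The server sends $v$ a single *wake-up*, at the earliest time for which an arc into $v$ is scheduled.
- At time $2T$ the flood stops, and packets still under way are discarded. The set $U$ consists of the vertices that fired before time $2T$.

### 2.4 Analysis of the Algorithm

**Lemma 2.3.** *In a valid call, the cutter returns a set $U$ with*
$$K_I\subseteq U\subseteq\{v\in K:d(v)<a+2\Delta\}.$$

*Proof.* Consider the flood without its deadline, of which the actual run is a prefix. Let $f(v)$ be the time at which $v$ fires.

We first show, by induction on firing times, that $d(v)\le a+f(v)\Delta/T$. If $v$ fires because of its label, this follows from $d(v)\le\ell(v)$. If it is woken through an arc $(u,v)$, then $f(v)\ge f(u)+w(u,v)T/\Delta$, and the claim follows from $d(v)\le d(u)+w(u,v)$. This proves the second inclusion.

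Call a round *busy* if some packet is under way in it, whether moving or queued. Call it *idle* otherwise. The flood creates at most $2q$ packets, each of which makes at most $\rho$ hops. In a busy round, at least one packet makes a hop. Hence at most $2q\rho$ rounds are busy.

Let $g(t)$ be the number of idle rounds up to time $t$. The function $g$ is nondecreasing and grows by at most one per round. It does not grow at all between the sending and the delivery of a packet.

Now let $v\in K_I$. Follow parents from $v$ for as long as they are in $K$. This gives a tree path $v_0,\dots,v_r=v$ in $K$. By (P1), all its vertices are in $K_I$. By (P2), either $v_0=\sigma$ or $p(v_0)$ is settled, so $\ell(v_0)=d(v_0)$. We claim that every $v_i$ fires and that
$$g(f(v_i))\le (d(v_i)-a)\,T/\Delta+i+1. \tag{1}$$

For $i=0$, this follows from $g(t)\le t$ and the firing rule. For $i>0$, consider the server of the cluster containing the arc $(v_{i-1},v_i)$.

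- The notice of $v_{i-1}$ reaches this server at a time $t_1$ with $g(t_1)=g(f(v_{i-1}))$.
- The server sends its wake-up to $v_i$ at a time $t_2\le t_1+\lceil w(v_{i-1},v_i)T/\Delta\rceil$.
- The wake-up arrives at a time $t_3$ with $g(t_3)=g(t_2)$, and $f(v_i)\le t_3$.

Therefore $g(f(v_i))\le g(f(v_{i-1}))+w(v_{i-1},v_i)T/\Delta+1$, which proves (1).

Since $d(v)-a<\Delta$ and $r+1\le q$, we get $g(f(v))<T+q$. Adding the busy rounds gives
$$f(v)<T+q+2q\rho\le2T.$$
So $v\in U$. ∎

**Lemma 2.4.** *A valid call makes only valid calls. It settles exactly the vertices of $K_I$, with their correct distances.*

*Proof.* We use induction on $\Delta$.

Let $\Delta=1$. If $\ell(v)=a$, then (P1) gives $d(v)=a$. Conversely, let $v\in K$ have $d(v)=a$. If $v\neq\sigma$, then $d(p(v))<a$ because weights are positive. So $p(v)\notin K$ by (P1), and $p(v)$ is settled by (P2). In either case $\ell(v)=a$.

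Let $\Delta>1$, and let $I_1,I_2$ be the two halves of $I$. A call on $K'$ in Step 4 satisfies (P1), because earlier sibling calls settle only their own vertices. For (P2), take $v\in K'_{I_1}\setminus\{\sigma\}$ whose parent is unsettled. Then $p(v)\in K$ and $a\le d(p(v))<d(v)$. Lemma 2.3 gives $p(v)\in U$. The vertices $p(v)$ and $v$ share a cluster, so $p(v)\in K'$.

By induction and Lemma 2.3, Step 4 therefore settles exactly $K_{I_1}$. Every vertex of $U'$ then has distance at least $a+\Delta/2$, which gives (P1) in Step 5. As before, an unsettled parent of a vertex of $K_{I_2}$ lies in $U'$ and in the same component, which gives (P2). So Step 5 settles exactly $K_{I_2}$. ∎

**Lemma 2.5.** *Every vertex belongs to at most $4(h+1)$ calls.*

*Proof.* By induction down the recursion, calls with the same window have disjoint vertex sets.

Let $v$ belong to a non-initial call with window $[a',a'+\Delta')$. Its parent call has a window $[a,a+2\Delta')$ with $a\le a'$. By (P1) and Lemma 2.3,
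$$a'\le d(v)<a+4\Delta'\le a'+4\Delta'.$$
For each of the $h+1$ possible widths $\Delta'$, at most four multiples $a'$ of $\Delta'$ satisfy this. ∎

**Theorem 2.6.** *Given a server system, there is a deterministic algorithm $\mathcal A_\sigma$ that computes all distances from $\sigma$ in $\tilde O(n)$ rounds. It uses only the routes of $\sigma$ and sends $O(\log n)$ packets on each of them.*

*Proof.* Correctness is Lemma 2.4. Apart from its children, a call consists of $O(1)$ tours and at most one flood. It takes $O(q(K)\rho)$ rounds and sends $O(1)$ packets over each link of $H[K]$.

A link is used only in calls containing its vertex, so Lemma 2.5 gives the packet bound. It also gives $\sum q(K)\le4(h+1)Ln$ over all calls, which proves the time bound. ∎

## 3 All-Pairs Shortest Paths in $\tilde O(n)$ Time and $\tilde O(n^2)$ Messages

Sections 3.2 and 3.3 construct a server system, and Section 3.4 runs all sources together. Section 3.5 handles negative weights. Section 3.6 treats asynchrony and the lower bounds. Every stage has a time bound that depends only on $n$, so the vertices know when to start the next stage.

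### 3.1 Preliminaries

#### 3.1.1 Announcements

Neighbors first exchange identifiers. We then compute a rooted spanning tree in $O(n\log n)$ rounds with $O(m+n\log n)$ messages [GHS83].

By pipelining on this tree, any $j$ items of $O(\log n)$ bits can be *announced* to all vertices in $O(n+j)$ rounds with $O(nj)$ messages. We announce the identifiers of the sources.

#### 3.1.2 Expanders and Random Walks

A graph has *conductance* at least $\Phi$ if every vertex set with at most half of the total degree has at least $\Phi$ times its total degree in outgoing edges.

**Theorem 3.1 (Chang and Saranurak [CS20]).** *There is a randomized CONGEST algorithm that, in $\mathrm{poly}(\log n)$ rounds and w.h.p., partitions the vertices of a graph with the following guarantees. At most half of the edges join different parts. Every part with more than one vertex induces a connected subgraph of conductance at least $\Phi=1/\mathrm{poly}(\log n)$.*

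Let $C$ be such a subgraph, with $\mu$ edges. Degrees below are taken in $C$. A *lazy walk* stays in place with probability $1/2$ and otherwise moves to a uniformly random neighbor. We use two standard facts.

- **Mixing** [SJ89]. There is $\tau=O(\Phi^{-2}\log n)$ such that a $\tau$-step lazy walk from any vertex ends at $v$ with probability at least $\pi(v)/2$, where $\pi(v)=\deg(v)/(2\mu)$. In particular, $C$ has diameter at most $\tau$.
- **Load.** Suppose that at most $\lambda\deg(v)$ walks start at each vertex $v$. Then, in every step, the expected number of walks crossing any given edge is at most $\lambda$. Indeed, one step preserves the bound $\lambda\deg(v)$ on the expected number at $v$, and each direction of an edge carries at most $\lambda/2$.

The next lemma is a standard form of routing in expanders; compare [LR99].

**Lemma 3.2.** *Consider a list of pairs of vertices of $C$ in which every vertex $v$ occurs at most $4n\deg(v)$ times. The pairs can be joined by paths of length at most $2\tau$, with at most $16n\tau$ paths on each edge.*

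*Proof.* Independently for each pair, choose a vertex $z$ according to $\pi$. From each end of the pair, take a $\tau$-step lazy walk conditioned on ending at $z$. Join the two walks and shorten the result to a path.

By mixing, any particular walk is chosen with at most twice its unconditioned probability. By the load fact, the expected number of paths on an edge is at most $2\cdot4n\cdot\tau$. This number is a sum of independent indicators, so it exceeds $16n\tau$ with probability at most $e^{-8n\tau/3}<n^{-2}$. A union bound over the edges proves the lemma. ∎

### 3.2 Construction of the Clusters

**Lemma 3.3.** *In $\tilde O(1)$ rounds and with $\tilde O(m)$ messages, we can w.h.p. partition $E$ into clusters of conductance at least $\Phi$, with every vertex in $L=O(\log n)$ clusters. Each cluster also obtains a rooted spanning tree of depth at most $\tau$.*

*Proof.* Apply Theorem 3.1, turn every part with at least one edge into a cluster, and repeat on the remaining edges. No edges remain after $O(\log n)$ repetitions, and each repetition puts a vertex in at most one cluster.

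Within each cluster, flood the smallest identifier for $\tau$ rounds and build a BFS tree from that vertex. The whole computation takes $\tilde O(1)$ rounds, and hence sends $\tilde O(m)$ messages. ∎

### 3.3 Construction of the Servers and Routes

**Theorem 3.4.** *A server system for $k$ sources, with $\rho=2\tau$, can be constructed w.h.p. in $\tilde O(n)$ rounds with $\tilde O(m+nk)$ messages.*

*Proof.* The clusters of Lemma 3.3 are edge-disjoint, so we handle them in parallel. Fix a cluster $C$ with $s\ge2$ vertices and $\mu$ edges, and put $\delta=\mu/s$.

*Choosing the servers.* The root of $C$ collects all identifiers and degrees over its tree. It orders the vertices by decreasing degree, breaking ties by identifier. Let $X$ be the shortest prefix whose total degree $\de(X)$ is at least $sk/(2n)$. The root broadcasts $\mu$ and the degree and identifier of the last vertex of $X$. This takes $\tilde O(s)$ rounds and messages.

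The vertices of degree less than $\delta$ have total degree less than $\mu$. So the others have total degree more than $\mu\ge s-1\ge sk/(2n)$. It follows that $X$ exists and that every $x\in X$ has $\deg(x)\ge\delta$. By the minimality of the prefix, $(|X|-1)\delta<sk/(2n)$. Multiplying by $s$ and using $s\le n$ gives
$$|X|\,\mu\le\mu+sk. \tag{2}$$

*Copying the cluster.* Every $x\in X$ starts $N=\lceil c\mu\log n\rceil$ independent lazy walks of length $\tau$, for a large constant $c$. Each walk carries the identifier of $x$ and a serial number. Vertices record how each walk passes through them.

We have $N/\deg(x)\le N/\delta=O(s\log n)$. By the load fact and a Chernoff bound, w.h.p. each edge is crossed by $O(n\log n)$ walks in each step. So we can allot $O(n\log n)$ rounds to each of the $\tau$ steps.

In expectation, at least $(c/4)\deg(v)\log n$ walks from $x$ end at $v$. Thus, w.h.p., every vertex $v$ receives at least $\deg(v)$ walks from every $x\in X$. For each $x$, it attaches each of its incident edges, with arcs and weights, to a different one of these walks. The walks then retrace their steps.

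Now every $x\in X$ knows all of $C$. This stage takes $\tilde O(n)$ rounds. It sends $\tilde O(|X|N)$ messages, which is $\tilde O(\mu+sk)$ by (2).

*Assigning the sources.* All members of $X$ now have the same information and can compute $X$ itself. By a common deterministic rule, they distribute the sources among themselves so that $x$ serves
$$k_x\le\left\lceil \frac{k\deg(x)}{\deg(X)}\right\rceil\le1+\frac{2n\deg(x)}{s}$$
of them.

*Choosing the routes.* For each source and each vertex $v$ of $C$, form the pair consisting of $v$ and the server of that source. A vertex occurs $k\le n$ times in the first role. A server $x$ occurs $sk_x\le n+2n\deg(x)$ times in the second. So Lemma 3.2 applies.

Every server computes the lexicographically first collection of paths satisfying that lemma. They all obtain the same collection without communicating. Each server then sends one packet along each of its routes, to tell the other end the source, the cluster, and the route.

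A packet waits at most $16n\tau$ packet-rounds at each of at most $2\tau$ edges. This stage therefore takes $\tilde O(n)$ rounds and $\tilde O(sk)$ messages.

Finally, over all clusters we have $\sum\mu=m$ and $\sum s\le Ln$, which gives the message bound. ∎

### 3.4 The Complete Algorithm

*Proof of Theorem 1.2.* Construct a server system by Theorem 3.4 and condition on its outcome. The solo execution of each $\mathcal A_\sigma$, including its own queues, is now fixed. It sends at most one packet per round in each direction of an edge.

Each edge lies on $\tilde O(n)$ routes, and each route carries $O(\log n)$ packets. So there is a known bound $R=\tilde O(n)$ on the number of packets that cross any edge in all $k$ solo executions together.

Each source $\sigma$ announces an independent uniform delay $r_\sigma\in\{1,\dots,R\}$. Divide time into phases. In phase $j$, we execute round $j-r_\sigma$ of $\mathcal A_\sigma$ for all $\sigma$, with separate queues for different sources.

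Fix a direction of an edge and a phase. Suppose that $\mathcal A_\sigma$ sends $c_\sigma$ packets in that direction overall. Then it sends one in this phase with probability at most $c_\sigma/R$. These events are independent across sources, and their probabilities sum to at most one. By Chernoff and union bounds, w.h.p. no edge carries more than $O(\log n)$ packets in any phase.

Phases of $\tilde O(1)$ rounds therefore reproduce every solo execution exactly. There are $R+\tilde O(n)=\tilde O(n)$ phases.

Each source has at most $Ln$ routes, each of length $\tilde O(1)$ and carrying $O(\log n)$ packets. The executions thus send $\tilde O(nk)$ messages, in addition to the $\tilde O(m+nk)$ messages of the setup. ∎

### 3.5 Extension to Negative Weights

We implement the bottom-up algorithm of [FHL+25], with the scaling of [BNW22, BCF23]. Only two kinds of operation are needed:

- APSP with nonnegative weights, on any subset of the arcs or on their reversals;
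- an announcement of $\tilde O(n)$ items.

Each operation costs $\tilde O(n)$ rounds and $\tilde O(n^2)$ messages. So it suffices to use polylogarithmically many of them.

In an ordered partition of $V$, an arc is *backward* if its tail is in a later part than its head. The next lemma gives a directed low-diameter decomposition [BNW22, ABC+24], using the random ordering of [CKR01]; see also [Li25].

**Lemma 3.5.** *Let the weights be nonnegative and let $D\ge2$ be even. With $O(\log n)$ operations, all vertices can learn a random ordered partition of $V$ with two properties:*

- *any $u,v$ in the same part satisfy $\mathrm{dist}(u,v)\le D$;*
- *each arc $e$ is backward with probability $O(w(e)\log^2n/D)$.*

*Proof.* First let every vertex learn its distances to and from all others. Start with the single unfinished part $V$, and refine all unfinished parts $Y$ simultaneously as follows.

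Call $x\in Y$ *out-light* if at most $|Y|/2$ vertices $y\in Y$ have $\mathrm{dist}(x,y)\le D/2$. Define *in-light* symmetrically. The root of the spanning tree announces a uniform radius $r\in\{0,\dots,D/2\}$ and an independent uniform ordering of $V$.

In this order, each out-light $x\in Y$ takes all untaken $y\in Y$ with $\mathrm{dist}(x,y)\le r$. These pieces are placed from right to left within the position of $Y$. Next, each in-light $x\in Y$ takes all untaken $y\in Y$ with $\mathrm{dist}(y,x)\le r$. These pieces are placed from left to right. The remainder goes in the middle and is declared finished.

Once the lightness of all vertices is announced, each vertex can determine and announce its piece. A refinement thus takes $O(1)$ operations. Each taken piece has size at most $|Y|/2$, so $O(\log n)$ refinements suffice.

A light vertex is taken at the latest by itself. So if $u,v$ are in the remainder, the out-ball of $u$ and the in-ball of $v$ of radius $D/2$ each contain more than half of $Y$. The balls intersect, and $\mathrm{dist}(u,v)\le D$.

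An arc $(u,v)$ inside $Y$ can become backward in only two ways. Either the first out-light center whose ball contains $u$ misses $v$, or the first in-light center whose ball contains $v$ misses $u$.

For the first case, let $x$ be the out-light center with the $i$-th smallest distance to $u$. We need $\mathrm{dist}(x,u)\le r<\mathrm{dist}(x,v)$, which has probability at most $2w(u,v)/D$. Independently, $x$ must precede the $i-1$ closer centers, which has probability $1/i$. The second case is symmetric. Summing over $i$ and over the refinements proves the bound. ∎

For a *potential* $\varphi:V\to\mathbb Z$, the *reduced weight* of an arc $(u,v)$ is $w(u,v)+\varphi(u)-\varphi(v)$.

**Lemma 3.6.** *Suppose that all weights are at least $-1$ and that every cycle $Z$ has $w(Z)\ge|Z|$. With $\tilde O(1)$ operations, all vertices can w.h.p. learn a potential of magnitude $O(n^2)$ whose reduced weights are nonnegative.*

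*Proof.* Let $w^+=\max(w,0)$. For each level $j=1,\dots,J$, draw $\Theta(\log n)$ independent partitions by Lemma 3.5, using $w^+$ and $D=2^j$. Choose $J=O(\log n)$ so large that w.h.p. no arc is backward at level $J$.

Fix one partition $(Y_1,Y_2,\dots)$. For $v\in Y_i$, let $\psi(v)\in(-n,0]$ be the least weight of a possibly empty path inside $Y_i$ ending at $v$. Put $\varphi(v)=\psi(v)-in$.

Arcs inside a part have nonnegative reduced weight, by the definition of $\psi$. An arc to a later part has reduced weight at least $-1-(n-1)+n=0$. So only backward arcs can be negative, and any potential of level $J$ proves the lemma.

We compute these potentials level by level. Let $P$ be a path attaining $\psi(v)$ at level $j$. There is a path $Q$ from $v$ back to the start of $P$ with $w(Q)\le w^+(Q)\le2^j$. The closed walk $PQ$ decomposes into cycles, and $w(P)\le0$. Hence
$$|P|\le w(P)+w(Q)\le2^j,\qquad w^+(P)\le w(P)+|P|\le2^j.$$

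For $j>1$, the partitions of level $j-1$ are independent of $P$, and each makes $O(\log^2n)$ arcs of $P$ backward in expectation. By Markov's inequality and independence, w.h.p. one of their potentials leaves at most $t=O(\log^2n)$ negative arcs on $P$. For $j=1$, the zero potential does so, since $|P|\le2$.

For each of these candidate potentials, start with $b\equiv0$ and repeat the following two steps $t+1$ times.

1. Replace $b(v)$ by the minimum of $b(u)+w(P')$ over all paths $P'$ from any $u$ to $v$ that stay inside the part and use only arcs of nonnegative reduced weight. This takes one APSP and one announcement.
2. Relax every arc inside a part once. This takes one announcement.

Every value $b(v)$ is the weight of a walk inside the part, so $b(v)\ge\psi(v)$. For the good candidate, the repetitions follow $P$ and give equality. The minimum over the candidates is therefore $\psi(v)$. ∎

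*Proof of Theorem 1.1.* Multiply all weights by $3n$. We maintain a potential known to all vertices, initially zero.

Suppose that the current reduced weights $\tilde w$ all exceed $-3B$, for an integer $B\ge1$. The weights $w'=\lceil\tilde w/B\rceil+1$ are at least $-1$. Since there are no negative cycles, $w'(Z)\ge|Z|$ for every cycle $Z$. Apply Lemma 3.6 to $w'$, and add $B$ times the resulting potential to the current one. All reduced weights now exceed $-2B$.

After $O(\log n)$ repetitions, each with the least admissible $B$, we have a polynomially bounded potential $\varphi$ whose reduced weights are at least $-3$. Add $3$ to each reduced weight and apply Theorem 1.2 with $S=V$. For a reachable pair $(u,v)$, the computed distance is
$$\min_P\big(3n\,w(P)+3|P|\big)+\varphi(u)-\varphi(v),$$
where $P$ ranges over simple paths from $u$ to $v$. Since $3|P|<3n$, the vertex $v$ recovers $\mathrm{dist}(u,v)$ by removing the potentials, dividing by $3n$, and rounding down. ∎

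### 3.6 Asynchronous Networks and Optimality

In an asynchronous network there are no rounds, and each message takes an unknown time of at most one unit. We use two classic results.

**Theorem 3.7 (Gallager, Humblet, and Spira [GHS83]).** *An asynchronous network whose vertices are awake can compute a rooted spanning tree in $O(n\log n)$ time with $O(m+n\log n)$ messages.*

**Theorem 3.8 (Awerbuch's synchronizer $\gamma$ [Awe85]).** *Given a leader, after a setup of $O(n\log n)$ time and $O(n^2)$ messages, each synchronous round can be simulated in $O(\log n)$ time. It costs $O(n)$ control messages, plus one acknowledgment per simulated message.*

**Corollary 3.9.** *Exact APSP can be computed w.h.p. in an asynchronous network without negative cycles in $\tilde O(n)$ time with $\tilde O(n^2)$ messages.*

*Proof.* Wake all vertices by flooding, elect a leader by Theorem 3.7, and simulate Theorem 1.1 by Theorem 3.8. The $\tilde O(n)$ simulated rounds add $\tilde O(n^2)$ control messages. ∎

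We close with the folklore counting argument for the matching lower bounds.

**Observation 3.10.** *On every connected network, a polynomial-time algorithm that solves weighted APSP with probability at least $2/3$ needs $\Omega(n^2)$ messages in the worst case. On a star, it also needs $\Omega(n)$ rounds.*

*Proof.* Fix a spanning tree. Give its edges independent uniform weights in $\{1,\dots,n\}$, equal in both directions, and give all other edges weight $n^2$. The correct output of any one vertex then determines all $n-1$ tree weights.

More than half of the vertices have at most three tree edges. Let $v$ be one of them, and fix all random coins. A received message, together with its round and its edge, is described by $O(\log n)$ bits. So over the executions in which $v$ receives at most $j$ messages, its output takes at most $n^{3+O(j+1)}$ values. Each value is correct for at most one of the $n^{n-1}$ weightings.

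For $j=cn$ with a small constant $c$, the probability that $v$ is correct after receiving at most $j$ messages is thus at most $n^{-2}$. By a union bound, with probability at least $2/3-1/n$, every such vertex receives more than $cn$ messages. A leaf of a star receives at most one message per round. ∎
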